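\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The exact order of the mean value\\ of the Erd\H os--Hooley Delta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta(n)$ be the largest number of divisors of $n$ whose logarithms lie in an interval of unit length. We prove that $\sum_{n\le x}\Delta(n)\asymp x(\log\log x)^{1+\zeta}$, and that the typical size of $\Delta(n)$ is $(\log\log n)^\zeta$ up to bounded factors. Here $\zeta$ is the growth exponent of an explicit extremal problem on binary trees, and $0.353<\zeta<0.431$. We also find the order of the mean value with a multiplicative weight whose average on the primes is at least $1$.

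\medskip\noindent
\textbf{Keywords:} concentration of divisors, average order, normal order, entropy.

\noindent
\textbf{2020 Mathematics Subject Classification:} primary 11N37; secondary 11K65.
\end{abstract}

\section{Introduction and statement of results}

The Erd\H os--Hooley function
$$\Delta(n):=\max_{u\in\mathbb R}\big|\{d\mid n:\ \e^u<d\le \e^{u+1}\}\big|$$
measures how tightly the divisors of $n$ can cluster. Hooley \cite{Ho} discovered the role of its mean value in Diophantine problems, and the classical theory is set out in \cite{HT}. We determine the order of magnitude of this mean value and that of the typical values of $\Delta$.

Given $A>0$, $y\ge1$, $c>0$ and $0<\eta<1$, let $\mathcal M_A(y,c,\eta)$ be the set of multiplicative functions $g\ge0$ such that $g(p^\nu)\le A^\nu$, $g(n)\ll_\eps n^\eps$ for all $\eps>0$, and
\begin{equation}\label{pnt}
\sum_{p\le x}g(p)=y\,{\rm li}(x)+O\big(x\e^{-c(\log x)^\eta}\big).
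\end{equation}
Put $S(x;g):=\sum_{n\le x}g(n)\Delta(n)$, and write $\log_2x$ for $\log\log x$. La Bret\`eche and Tenenbaum \cite[th.~1.1]{BT1} showed that, in this class,
$$S(x;g)\ll x(\log x)^{2y-2}\e^{a\sqrt{\log_2x}}\qquad(a>\sqrt2\log2).$$
For $g=\one$, Koukoulopoulos and Tao \cite{KT} replaced the last factor by $(\log_2x)^{11/4}$. The best published estimates are
$$x(\log_2x)^{1.35332}\ll S(x;\one)\ll x(\log_2x)^{5/2},$$
due respectively to Ford, Koukoulopoulos and Tao \cite{FKT} and to La Bret\`eche and Tenenbaum \cite{BT2}. Weighted moments are bounded in \cite{BT3}. We close the gap up to constant factors.

\begin{theorem}\label{T1}
There is an absolute constant $\zeta$, described in Theorem \ref{T3}, such that for all $g\in\mathcal M_A(y,c,\eta)$ and all large $x$ we have
$$S(x;g)\asymp_g\begin{cases}x(\log_2x)^{1+\zeta}&\text{if }y=1,\\ x(\log x)^{2y-2}&\text{if }y>1.\end{cases}$$
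\end{theorem}

For $y>1+\frac12\sqrt2$ the upper bound was already known: see \cite[\S1]{BT1}.

Consider now the normal order, writing pp for ``on a set of natural density $1$''. After the work of Maier and Tenenbaum \cite{MT1,MT2}, the bounds
$$(\log_2n)^{0.35332}\le\Delta(n)\le(\log_2n)^{0.61025}\qquad{\rm pp}$$
were obtained by Ford, Green and Koukoulopoulos \cite{FGK} and in \cite[th.~1.3]{BT1} respectively. Recent results on a fixed number of close divisors are due to Mao and Song \cite{MS} and to Hou and Zhao \cite{HZ}.

\begin{theorem}\label{T2}
If $\xi(n)\to\infty$, then
$$(\log_2n)^\zeta/\xi(n)\le\Delta(n)\le\xi(n)(\log_2n)^\zeta\qquad{\rm pp}.$$
\end{theorem}

Thus the mean of $\Delta$ on $[1,x]$ exceeds its median by a factor of exact order $\log_2x$.

We now define $\zeta$. All trees are finite and rooted. Each internal vertex $v$, called a \emph{node}, has a left child $v'$ and a right child $v''$. The parent of $v$ is $v^+$, and $u<v$ means that $u$ is a strict descendant of $v$. A \emph{column} is a map $\omega$ from the leaves to $\{0,1\}$. For each node we put
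$$\delta_v:=\omega(\text{leftmost leaf of }v')-\omega(\text{leftmost leaf of }v''),$$
and we write $\delta_J:=(\delta_v)_{v\in J}$. A \emph{timing} assigns to the nodes real numbers $t_v\ge1$ with $t_v\le t_{v^+}$. It is \emph{admissible} if there are random columns $\omega(s)$ $(s>1)$, with piecewise constant law, such that $\delta_v(s)=0$ for $s\ge t_v$ and
\begin{equation}\label{adm}
\int_1^\infty H\big(\delta_J(s)\big)\dd s\ge\sum_{v\in J}t_v\qquad\text{for every set $J$ of nodes}.
\end{equation}
Here $H$ is Shannon entropy, in natural logarithms. The leaves stand for close divisors, and $\omega(s)$ records which of them contain a prime $p$ with $\log_2p\approx s$. Let $k(L)$ be the largest number of leaves of a tree having an admissible timing with all $t_v\le L$.

\begin{theorem}\label{T3}
There are constants $\zeta$ and $C$ such that $k(L)\le L^\zeta\le k(CL)$ for all $L\ge1$. Moreover $\zeta\le(\log2)/\log5=0.4306\ldots$
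\end{theorem}

Theorem \ref{T2} and \cite{FGK} give $\zeta>0.35332$. We obtain neither a closed form for $\zeta$ nor an asymptotic formula for $S(x;g)$. A lower bound $S(x;\one)\gg x(\log_2x)^{3/2}$ has been quoted, for instance in \cite{Bo}. It is not claimed in the published paper \cite{BT2}, and Theorem \ref{T1} rules it out.

The proof owes much to earlier work. Condition \eqref{adm} is a variant of the entropy condition of \cite{FGK}. The counting argument of Lemma \ref{test}, the grafting of trees, and the use of symmetry and submodularity in Lemma \ref{ent} adapt ideas of that paper, and our mixed norms are akin to its recursions on cells. Lemma \ref{hit} is the argument of \cite{MT1}, and Lemma \ref{crude} is the moment method of \cite{Te1}. The decomposition at the maximum in Section \ref{S5} follows the heuristic of \cite{KT} and the lower bound of \cite{FKT}.

Three points are new. Linear relations between the divisors never help (Lemma \ref{unshare}), so that only trees matter. The problem on trees is stable: a relative error $1/(\log s)^2$ at every time $s$ is repaired by a bounded dilation (Lemma \ref{retime}). Finally, trees of any size can be compared with random subset sums by local arguments whose errors are summable along each branch.

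From now on $c$ denotes a small positive constant, which may vary, and $\eta$ is a free symbol.

\section{Timed trees: proof of Theorem \ref{T3}}

\subsection{Mixed norms}

Let $f\ge0$ be a non-zero, finitely supported function of variables $x_1,\dots,x_n$ carrying weights $a_1,\dots,a_n>0$. Define the \emph{partial norms} $f_j$ and the norm $\|f\|$ by
$$f_n:=f,\qquad f_{j-1}:=\Big(\sum_{x_j}f_j^{1/a_j}\Big)^{a_j},\qquad\|f\|:=f_0.$$
By Minkowski's inequality, $\|f\|$ is largest when the variables are listed by decreasing weight, and the order of variables of equal weight is immaterial. This order is understood unless another is specified. For a fixed order, H\"older's inequality gives $\|f\tilde f\|\le\|f\|\,\|\tilde f\|$, the weights on the left being the sums of those on the right.

The \emph{Gibbs law} of $f$ is given by $\nu(x_j\mid x_1,\dots,x_{j-1}):=(f_j/f_{j-1})^{1/a_j}$. On the support of $f$ we have
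\begin{equation}\label{gibbs}
f(x)=\|f\|\prod_j\nu(x_j\mid x_1,\dots,x_{j-1})^{a_j}.
\end{equation}
Conversely, this product has norm $1$ for any law $\nu$. Taking logarithms and expectations in \eqref{gibbs}, we see that $\log\|\one_\Omega\|$ is the maximum of $\sum_ja_jH(x_j\mid x_1,\dots,x_{j-1})$ over all laws on $\Omega$, and that only the Gibbs law attains it.

\subsection{Extremal laws}

Give the nodes of a tree weights $w_v>0$ with $w_v\ge w_{v^+}$, and put $w_{v^+}:=0$ at the root. An \emph{upper set} $\B$ is a set of nodes closed under taking parents. Let $\Omega(\B)$ be the set of vectors $\delta_\B$ arising from columns with $\delta_v=0$ for $v\notin\B$. Give $\delta_v$ the weight $w_v$ and put
\begin{equation}\label{V}
V(\B,w):=\log\|\one_{\Omega(\B)}\|=\max\int_0^\infty H\big(\delta_{\{v\in\B:\,w_v\ge\theta\}}\big)\dd\theta .
\end{equation}
This is homogeneous in $w$, and convex since entropy is submodular. Changing the weights by $h_v$ changes it by at most $(\log3)\sum_{v\in\B}|h_v|$.

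Let $z_v:=1$ if $\omega$ is constant on the leaves of $v$, and $z_v:=0$ otherwise. Suppose that the $\delta_u$ $(u<v)$ are given. If $z_{v'}=z_{v''}=1$, the possible values of $\delta_v$ are $0,\pm1$, and only the first gives $z_v=1$. There are two possible values if $z_{v'}+z_{v''}=1$, and one otherwise. Hence, for any function $\phi$,
\begin{equation}\label{gamma}
\sum_{\delta_v}\phi(z_v)=\sum_{\gamma_v\in\{0,1\}}2^{z_{v'}+z_{v''}-z_v-1}\phi(z_v),\qquad\text{where }z_v:=\gamma_vz_{v'}z_{v''}\text{ on the right}.
\end{equation}
In a norm, we may therefore replace $\delta_v$ by the free variable $\gamma_v$ on inserting the factor
$$\chi_v:=2^{w_v(z_{v'}+z_{v''}-z_v-1)}.$$
In a product of these factors over an upper set containing $v$, the exponent of $2^{z_v}$ is $w_{v^+}-w_v\le0$.

Call $w$ \emph{regular} if $2\le w_v/w_{v^+}\le8$ at all nodes but the root. A \emph{layer} is a level set of such a $w$. For a subset $J$ of a layer, let $H_\B(J)$ be the entropy of $\delta_J$, given all heavier variables, under the Gibbs law of $\Omega(\B)$.

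\begin{lemma}\label{law}
Let $w$ be regular.

{\rm(i)} Given the heavier variables, the law of a layer is invariant under a reflection $\delta_v\mapsto c_v-\delta_v$ in any one coordinate, where $c_v$ depends only on the $\delta_u$ with $u<v$.

{\rm(ii)} For $v\in J\cap\B$, the difference $H_\B(J)-H_\B(J\smallsetminus\{v\})$ lies in $[1.03,\log3]$ if no child of $v$ is in $\B$, and in $[0,0.896]$ otherwise.

{\rm(iii)} If $v\notin\B$, $v^+\in\B$ and $\varrho:=w_{v^+}/w_v$, then
$$\log(1+2^{1-\varrho})\le\frac{V(\B\cup\{v\},w)-V(\B,w)}{w_v}\le\log\big(1+2(\tfrac23)^\varrho\big).$$
\end{lemma}

\begin{proof}
Let $v\in\B$ be listed last in its layer, and let $Z$ be the partial norm over the lighter variables. By \eqref{gamma}, $Z$ is the norm of $\prod\chi_u$ in the corresponding $\gamma_u$. So it depends on the other variables only through the $z$'s. The conditional law of the layer is proportional to $Z^{1/w_v}$. Since the set of possible values of $\delta_v$ has a reflection preserving $z_v$, this proves (i).

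Put $p:=v^+$. The product $\prod\chi_u$ equals $2^{w_pz_v}\prod_{u\ge p}2^{-(w_u-w_{u^+})z_u}$ times a function independent of $z_v$ and $\gamma_p$. The product over $u\ge p$ is $1$ if $z_v\gamma_p=0$, and always lies in $[2^{-w_p},1]$. Hence
$$r:=\big\{Z(z_v=1)/Z(z_v=0)\big\}^{1/w_v}\in\big[(\tfrac32)^\varrho,2^\varrho\big],$$
with $r=1$ at the root. When $z_{v'}=z_{v''}=1$, the conditional probability of $\delta_v=0$ is thus $r/(2+r)\in[\frac13,\frac12]$, and the values $\pm1$ are equally likely. The entropy of such a law is at least $\frac32\log2>1.03$. If a child of $v$ lies in $\B$, its $z$ equals $1$ with probability at most $\frac12$, and the entropy of $\delta_v$ given its descendants is at most $\frac12\log6<0.896$. This proves (ii).

For (iii), apply the above to $\B\cup\{v\}$. Summing over $\delta_v$, instead of fixing $\delta_v=0$, multiplies $Z$ by $(1+2/r)^{w_v}$.
\end{proof}

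\subsection{Schemes}

Put $\eps(s):=\{\log(s+\e^{10})\}^{-2}\le1/100$. Fix $b\ge1$, a timing with values $\ge b$, and regular weights. The nodes of $\B_s:=\{v:t_v>s\}$ are called \emph{active} at time $s$. Put $H_s:=H_{\B_s}$ for $s>b$, and $H_s:=0$ for $s\le b$. Let $t_v^-$ be the maximum of $b$ and the times of those children of $v$ that are nodes. These data form a \emph{scheme} if
\begin{equation}\label{scheme}
\int_0^\infty H_s(J)\dd s\ge\sum_{v\in J}t_v\{1+\eps(t_v)\}\qquad\text{for every subset $J$ of a layer}.
\end{equation}
By the chain rule, the timing of a scheme is admissible. Multiplying $b$ and all times by a constant $\ge1$ preserves \eqref{scheme}.

\begin{lemma}\label{close}
Let $0.99\le\kappa(s)\le1$ and $e_v\ge0$. Suppose that $\int H_s(J)\dd s\ge\sum_{v\in J}(e_v+\int_0^{t_v}\kappa)$ for all subsets $J$ of a layer $\mathcal L$. If $0\le s_v\le t_v$ and $J(s):=\{v\in\mathcal L:s_v<s<t_v\}$, then
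$$\int_0^\infty\big\{H_s(J(s))-\kappa(s)|J(s)|\big\}\dd s\ge\sum_{v\in\mathcal L}\min\{0.03(t_v-s_v),\ e_v+0.03s_v\}.$$
\end{lemma}

\begin{proof}
Use Lemma \ref{law}(ii). If $s_v\ge t_v^-$, replacing $s_v$ by $t_v$ lowers the integral by at least $0.03(t_v-s_v)$. If $s_v<t_v^-$, replacing $s_v$ by $0$ lowers it by at least $0.09s_v$. After all these replacements the hypothesis applies.
\end{proof}

\begin{lemma}\label{retime}
Let $b$ be a large absolute constant and $\kappa:=1-\eps$. Suppose that a tree has a timing with values in $[b,L]$ such that
$$\Lambda(t,w):=\int_b^\infty V(\B_s,w)\dd s-\sum_vw_v\int_0^{t_v}\kappa(s)\dd s\ge0$$
for all regular $w$. Then the same tree carries a scheme with times at most $2L$.
\end{lemma}

\begin{proof}
We may assume that there is a node. Let $\mathcal W$ be the polytope of regular weights equal to $1$ at the root. Let $M(L')$ be the maximum of $\min_{\mathcal W}\Lambda(t,\cdot)$ over timings with values in $[b,L']$. This is continuous, and $M(b)<0\le M(L)$. Choose $L'\le L$ with $M(L')=0$ and an optimal timing $t$. Choose $w$ in the relative interior of the convex set $\mathcal Z\subset\mathcal W$ on which $\Lambda(t,\cdot)$ vanishes. By homogeneity, $w$ minimises $\Lambda(t,\cdot)$ among all regular weights.

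The maximum in \eqref{V} is attained by a unique law. Hence, for $J$ in a layer, the right derivative of $\Lambda(t,\cdot)$ at $w$ in the direction $\one_J$ is
\begin{equation}\label{der}
\int_0^\infty H_s(J)\dd s-\sum_{v\in J}\int_0^{t_v}\kappa(s)\dd s .
\end{equation}
By Lemma \ref{law}(ii), this is negative when $J=\{v\}$ and $t_v=t_v^-$. Consequently:
\begin{equation}\label{star}
\text{if $w_v$ can be increased without loss of regularity, then }t_v>t_v^-.
\end{equation}

Suppose that some ratio $w_v/w_{v^+}$ equals $2$, and take a lowest such $v$. By \eqref{star}, we may decrease $t_v$ by a small $h>0$. The ratio equals $2$ throughout $\mathcal Z$. For weights near $\mathcal Z$, the upper bound in Lemma \ref{law}(iii) is below $0.97$, so that $\Lambda$ increases by at least $0.02h$. Away from $\mathcal Z$, the function $\Lambda$ is bounded below by a positive constant. Hence $M(L')>0$, a contradiction.

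Suppose next that some ratio equals $8$, and take a highest such $v$. Then \eqref{star} applies to $v^+$, so we may increase $t_v$. Near $\mathcal Z$, the lower bound in Lemma \ref{law}(iii) exceeds $1.03$, and we reach the same contradiction. Thus all ratios lie strictly between $2$ and $8$, and \eqref{der} is non-negative for every $J$.

It remains to dilate time. By Lemma \ref{close},
$$\Sigma(s):=\int_s^\infty\big\{H_u(J)-\kappa(u)|J\cap\B_u|\big\}\dd u\ge0.03\sum_{v\in J}\min\{s,(t_v-s)^+\}.$$
Define $\psi$ by $\psi(0)=0$ and $\psi'(s):=1+1000\int_{b/4}^{\max(s,b/4)}\eps(u)\dd u/u$. For large $b$ we have $1\le\psi'\le2$. Integrating by parts and keeping the range $[t_v/4,t_v/2]$ for each $v$, we get
$$\int_0^\infty\psi'(u)\big\{H_u(J)-\kappa(u)|J\cap\B_u|\big\}\dd u=\Sigma(0)+\int_0^\infty\psi''\Sigma\ge7\sum_{v\in J}t_v\eps(t_v).$$
Also $\int_0^t\psi'\eps\le4t\eps(t)$ for $t\ge b$. Hence the times $\psi(t_v)$, with $\psi(b)$ in place of $b$, satisfy \eqref{scheme}.
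\end{proof}

An admissible timing, multiplied by $b$, satisfies the hypothesis of Lemma \ref{retime}: apply \eqref{adm} to the sets $\{v:w_v\ge\theta\}$ and use \eqref{V}. Therefore
\begin{equation}\label{exist}
\text{for each $L\ge1$ there is a scheme with $k(L)$ leaves and times }O(L).
\end{equation}

\subsection{Completion of the proof}

If $J$ is the set of all nodes, then $H(\delta_J(s))\le(|\B_s|+1)\log2$. So \eqref{adm} gives $k(L)\ll L$.

Multiply the times of an optimal tree for $L_1$ by $L_2$, and graft an optimal tree for $L_2$ on each leaf. Use the rescaled first law for $s>L_2$, and independent copies of the second for $s\le L_2$. This shows that $k(L_1L_2)\ge k(L_1)k(L_2)$.

Conversely, take the scheme \eqref{exist} for $L=L_1L_2$, and put $s:=L_2/2$. For $J\subset\B_{L_2}$, Lemma \ref{close} and the chain rule give
$$\int_s^\infty H(\delta_J(u))\dd u\ge\sum_{v\in J}(t_v-s+0.03s).$$
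So the times $1+(t_v-s)/(0.03s)\ll L_1$ are admissible for the tree whose nodes are those of $\B_{L_2}$. The subtrees hanging from it are admissible with times at most $L_2$. Hence $k(L_1L_2)\le k(CL_1)k(L_2)$.

It follows that $\zeta:=\lim\log k(L)/\log L$ exists, and that $k(L)^n\le k(L^n)\le k(CL)^n$ for all $n$. This proves the first assertion.

For the second, take an admissible timing. By concavity of entropy we may assume that the laws are invariant under $\omega\mapsto1-\omega$. For $s\le1$ use a random constant column. Let $\omega_v$ be the restriction of $\omega$ to the leaves of $v$, put $p_v(s):=\PP(z_v=1)$, and set
$$d_v:=\sum_{u\le v}t_u-\int_0^\infty\{H(\omega_v)-\log2\}\dd s,$$
with $d_v=t_v=0$ at the leaves. The entropy of $(\delta_u)_{u\le v}$ is $H(\omega_v)-p_v\log2$. So, if $I(s)$ is the mutual information of $\omega_{v'}$ and $\omega_{v''}$,
$$d_v\le(\log2)\int_0^{t_v}(1-p_v)\dd s,\qquad d_v-d_{v'}-d_{v''}=\int_0^{t_v}(1-\log2+I)\dd s .$$
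Thus $0.4d_v-d_{v'}-d_{v''}$ is at least the integral over $[0,t_v]$ of $1-\log2+I-0.6(1-p_v)\log2$. This integrand always exceeds $-0.11$. For $s>\max(t_{v'},t_{v''})$, the quantity $\log2-I$ is the binary entropy of $p_v$, and the integrand is at least $1-\log(1+2^{0.6})>0.077$.

Therefore $\phi_v:=d_v-0.19t_v$ satisfies $\phi_{v'}+\phi_{v''}\le0.4\phi_v$. At every node, $0.1\le0.1t_v\le\phi_v\le t_v$. If all times are at most $L$, the number of nodes of depth $j$ is thus at most $\min(2^j,10L\cdot0.4^j)$. Summing over $j$ gives $k(L)\ll L^{(\log2)/\log5}$. \qed

\section{The Poisson model: upper bound}

\subsection{The model}

Consider random \emph{points} whose \emph{times} $s_1<s_2<\cdots$ form a Poisson process of intensity $y$ on $(0,\infty)$. Given the times, the points receive independent \emph{values} $X_i$, with $\log X_i$ uniform on the cell $(\lceil s_i\rceil-1,\lceil s_i\rceil]$. The $\log X_i$ then also form a Poisson process of intensity $y$, and the conditional density of $X_i$ is at most $\e^{1-\lceil s_i\rceil}$.

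Let $N(a,n]$ count the times in $(a,n]$. For integers $0\le a\le n$, let $D(a,n)$ be the largest number of subsets of these points whose sums of values lie in one closed interval of length $\e^a$. It has the same law as $D(n-a):=D(0,n-a)$. In this section and the next, $y=1$.

\begin{proposition}\label{up}
There are events $G_m$ $(m\ge m_0)$, with $1-\PP(G_m)\ll\exp(-m^{2/3})$, on which $D(n)\ll n^\zeta D(\min(2m,n))$ for all $n\ge1$. The implied constants are absolute.
\end{proposition}

\subsection{Removing linear relations}

A \emph{filtration} $\F$ of a finite-dimensional rational space $U$ is a family $\F^\theta={\rm span}\{e_j:a_j\ge\theta\}$ $(\theta>0)$, where $(e_j)$ is a basis with weights $a_j>0$. Its \emph{mass} is $\sum a_j=\int\dim\F^\theta\dd\theta$. The coordinates $x(e_j)$ define a mixed norm for functions on $U^*$, which depends only on $\F$. The product in \eqref{gibbs} then equals $\exp\int_0^\infty\log\nu(x|_{\F^\theta})\dd\theta$, where $\nu(x|_W)$ is the probability of having the same restriction to $W$ as $x$.

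To \emph{truncate} $\F$ at $\theta$ is to replace $a_j$ by $\min(a_j,\theta)$. Two filtrations $\F,\mathcal G$ of subspaces of one space have a common adapted basis. Adding the weights gives a filtration $\F\boxplus\mathcal G$ of the sum of these subspaces, with
\begin{equation}\label{box}
(\F\boxplus\mathcal G)^\theta=\F^\theta+\mathcal G^\theta+\sum_{0<\alpha<\theta}\F^\alpha\cap\mathcal G^{\theta-\alpha}.
\end{equation}

Now take distinct vectors of $\{0,1\}^N$, called \emph{rows}. Split them according to the highest coordinate at which they differ, and iterate. We get a tree whose leaves are the rows. Let $t_v$ be the coordinate used at $v$.

Fix an index $i$, which we often omit from the notation. Let $U_{v,i}$ be the span of the differences of rows below $v$, restricted to coordinates $\ge i$. It is zero unless $v$ is a node with $t_v\ge i$. In that case
$$U_v=(U_{v'}+U_{v''})\oplus\Q e_v,$$
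where $e_v$ is the difference of the leftmost rows of $v'$ and $v''$. Indeed, the vectors of $U_{v'}+U_{v''}$ vanish at the coordinate $t_v$. Let $\Omega_{v,i}\subset U_{v,i}^*$ be the set of forms $x$ for which some column $\omega$ satisfies $x(\xi-\xi')=\omega(\xi)-\omega(\xi')$ for all rows $\xi,\xi'$ below $v$. Evaluation at coordinate $i$ is an element $x_{v,i}$ of this set.

Given weights with $w_v\ge w_{v^+}$, define $\F_{v,i}$ inductively by adjoining $e_v$, with weight $w_v$, to $\F_{v',i}\boxplus\F_{v'',i}$. Note that $w_v$ is the least weight. The mass is the total weight of $\B^{v,i}:=\{u\le v:t_u\ge i\}$. By \eqref{box} and induction,
\begin{equation}\label{compat}
\text{the restriction map $U_{v,i}\to U_{v,i+1}$ sends $\F_{v,i}^\theta$ into $\F^\theta_{v,i+1}$}.
\end{equation}

\begin{lemma}\label{unshare}
For the filtration $\F_{v,i}$ we have $\log\|\one_{\Omega_{v,i}}\|\le V(\B^{v,i},w)$, where $V$ refers to the subtree rooted at $v$.
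\end{lemma}

\begin{proof}
Let $\B$ be an upper subset of $\B^{v,i}$, and let $p$ run over the roots of the subtrees left on deleting $\B$. Introduce separate variables $x_p\in U_p^*$, weighted by $\F_p$, and variables $\gamma_u\in\{0,1\}$ of weight $w_u$ for $u\in\B$. Put $z_p:=\one_{x_p=0}$, $z_u:=\gamma_uz_{u'}z_{u''}$ and
$$F_\B:=\prod_p\one_{\Omega_p}(x_p)\prod_{u\in\B}\chi_u .$$
For $\B=\varnothing$ the norm of $F_\B$ is $\|\one_{\Omega_v}\|$. For $\B=\B^{v,i}$ it is $\exp V(\B^{v,i},w)$, by \eqref{gamma}. So it suffices to show that $\|F_\B\|\le\|F_{\B\cup\{p\}}\|$ when $t_p\ge i$.

List $x_p(e_p)$ last among the coordinates of $x_p$. Given the others, its possible values are among those counted in \eqref{gamma}, so we may replace it by $\gamma_p$. Thus $\|F_\B\|$ is at most the norm of
$$F_{\B\cup\{p\}}=f'(x_{p'})\,f''(x_{p''})\,\Psi(z_{p'}z_{p''},\text{other variables}),$$
with the constraint that $x_{p'}$ and $x_{p''}$ share their coordinates along $U_{p'}\cap U_{p''}$. Here $f'=2^{w_pz_{p'}}\one_{\Omega_{p'}}$, and $f''$ is similar. By the remark following \eqref{gamma}, $\Psi(1,\cdot)\le\Psi(0,\cdot)$.

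We separate the shared coordinates one by one, starting with the last. Let $x$ be this coordinate, and let $\alpha,\beta$ be its weights in $\F_{p'},\F_{p''}$. Replace it by consecutive variables $x',x''$ of weights $\alpha,\beta$, used in $x_{p'},x_{p''}$ respectively. Fix the earlier variables, and let $K(x',x'')$ be the partial norm over the later ones.

No later variable is shared. So, if $\Psi$ were replaced by $\Psi(0,\cdot)$, then $K$ would be a product $P(x')Q(x'')$. The true $K$ agrees with this product, except that it may be smaller at $(0,0)$. By lowering $Q(0)$ we can arrange that $PQ\le K$, with equality for $x'=x''$. H\"older's inequality then bounds the norm of $K(x,x)$, for the weight $\alpha+\beta$, by $\|P\|\,\|Q\|\le\|K\|$.

Thus separation does not decrease the norm. Neither does the final reordering by decreasing weight.
\end{proof}

\subsection{A counting lemma}

Call an integer $t$ \emph{typical} if $|s_i-i|\le t^{0.9}$ for all $i\le t$. This fails with probability $\ll t\exp(-ct^{0.8})$.

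A \emph{test} at level $t$ consists of integers $r\le t^{0.01}$ and $1\le i_0\le t$, two decreasing sequences of spaces $E_i'\subset E_i\subset\Q^r$ $(i_0\le i\le t)$, and probability laws $\nu_i$ on $E_i/E'_i$. It \emph{fails} if there are $x_1,\dots,x_t\in\{0,\pm1\}^r$ such that $|\sum x_iX_i|_\infty\le1$, $E_i={\rm span}\{x_j:j\ge i\}$ for $i\ge i_0$, and
\begin{equation}\label{fail}
\sum_{i_0\le i\le t}\big\{-\log\nu_i(x_i+E_i')-\dim(E_i/E_i')\big\}<-t^{0.95}.
\end{equation}

\begin{lemma}\label{test}
Condition on the times, and let $t$ be large and typical. A given test fails with probability at most $\exp(-\frac12t^{0.95})$.
\end{lemma}

\begin{proof}
Sums run over $i_0\le i\le t$. Put $Y_i:=\lfloor X_i\e^{-i_0}\rfloor$ and $R:=\exp(2t^{0.9})$. Then $Y_i\le R\e^{i-i_0}$, and $Y_i$ takes any given value with probability at most $R\e^{i_0-i}$. Failure implies $|\sum x_iY_i|_\infty\le R$.

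Since $\prod\nu_i$ is a probability, at most $\exp\{\sum\dim(E_i/E'_i)-t^{0.95}\}$ sequences of cosets satisfy \eqref{fail}. For each of them fix, if possible, representatives $\tilde x_i\in\{0,\pm1\}^r$ generating the spaces $E_i$. Then $x_i-\tilde x_i\in E_i'\cap\{0,\pm1,\pm2\}^r$.

Going down from $i=t$, select greedily from these sets independent vectors $e_j$, at indices $i_j$. We have $\sum_j(i_j-i_0+1)\le\sum\dim E'_i$. By Cramer's rule,
$$\sum(x_i-\tilde x_i)Y_i=\sum_j\lambda_je_j,\qquad|\lambda_j|\le(2r)^rtR\e^{i_j-i_0}.$$
On rounding the $\lambda_j$, we see that the integer vector $\sum\tilde x_iY_i$ lies in a fixed set with at most $R^{O(r)}\exp\sum\dim E_i'$ elements.

It takes each value with probability at most $R^{O(r)}\exp(-\sum\dim E_i)$, as one sees by fixing all $Y_i$ except those at which $\dim E_i$ jumps. Multiply the three estimates and use $r\log R\ll t^{0.91}$.
\end{proof}

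We apply this to $r+1$ rows $\xi^0,\dots,\xi^r$ below a node $v$ of time $t$, with $x_i:=(\xi^j_i-\xi^0_i)_j$. Then $E_i$ is identified with $U_{v,i}^*$, and we take for $E_i'$ the annihilator of $\F^\theta_{v,i}$. These spaces decrease by \eqref{compat}.

Each test used below is determined by the following data:
\begin{itemize}
\item the tree of the $r+1$ rows, with its times;
\item the spaces $E_i$, for which there are at most $(t3^r+1)^r$ choices;
\item the weights up to a common factor, for which there will be $t^{O(r)}$ choices;
\item the position of $\theta$ among the at most $rt$ jumps of the filtrations.
\end{itemize}
So the tests at level $t$ belong to a fixed family of size at most $\exp(t^{0.03})$. Let $G_m$ be the event that every $t\ge m$ is typical and that none of its tests fails. Its probability is as stated in Proposition \ref{up}.

\subsection{Completion of the proof}

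Assume that $G_m$ holds and $n>2m$. Then $s_m\le2m$ and $N(0,n]\le2n$. Take $D(n)$ rows whose sums lie in a unit interval. At most $D(2m)$ of them can agree on all coordinates $\ge m$, and we keep one from each such class. The resulting tree has $m\le t_v\le2n$. We must show that it has $O(n^\zeta)$ leaves.

\medskip\noindent\emph{Step 1: decay of the times.}
Fix $v$, and consider the nodes at depth at most $3$ below $v$, with one row for each leaf of this small tree. Use unit weights, $i_0=1$, and the Gibbs laws of the $\one_{\Omega_{v,i}}$. Integrate the negation of \eqref{fail} over $0<\theta\le15$. Lemma \ref{unshare} and the bound $V(\B,\one)\le(|\B|+1)\log2$ give
$$(1-\log2)\sum t_u\le t_v\log2+15t_v^{0.95}.$$
So these nodes have total time at most $2.3t_v$, and one of the depths $1,2,3$ has total time at most $0.44t_v$. By induction, $Q_v:=\sum_{u\le v}t_u\le5t_v$. Hence $Q_{v'}+Q_{v''}\le\frac45Q_v$, and
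\begin{equation}\label{decay}
\text{the nodes at depth $\ge j$ below $v$ have total time at most }5(\tfrac45)^jt_v .
\end{equation}

\noindent\emph{Step 2: truncated filtrations.}
Let $w$ be regular. Round each $w_v$ up to a number $h2^j$, with integers $j$ and $t_v\le h\le2t_v$. The ratios $w_v/w_{v^+}$ now lie in $[1,9]$, and $\Lambda(t,w)$ changes by $O(\sum w_v)$.

Put $\theta_v:=w_vt_v^{0.001}$. Modify the definition of $\F_{v,i}$ by truncating $\F_{v',i}$ and $\F_{v'',i}$ at $\theta_v$ before adding them. Property \eqref{compat} persists, and all weights in $\F_{v,i}$ are at most $2\theta_v$.

Call a vertex $v$ \emph{young} at $i$ if, for every node $u\le v$, the set $\B^{u,i}$ has total weight at most $\theta_u$. In this case no truncation has any effect below $v$. Otherwise call $v$ \emph{old}. Then some $u\le v$ has a descendant of time $\ge i$ at depth $\gg\log t_u$. By \eqref{decay}, a node $v$ is therefore old only for $i\ll t_v^{1-c}$.

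For young $v$, let $\nu_{v,i}$ be the Gibbs law of $\one_{\Omega_v}$. For old $v$, let it be the Gibbs law of $\one_{\Omega_v}f_{v'}f_{v''}$, where
$$f_u(x):=\exp\int_0^{\theta_v}\log\nu_{u,i}(x|_{\F_u^\theta})\dd\theta\qquad(u=v',v'').$$
Each $f_u$ has norm $1$ for the truncated filtration. Summing over $x(e_v)$ and applying the inequalities of H\"older and Minkowski, we get $\|\one_{\Omega_v}f_{v'}f_{v''}\|\le3^{w_v}$.

Put
$$\ell_{v,i}:=-\int_0^\infty\log\nu_{v,i}(x_{v,i}|_{\F_v^\theta})\dd\theta .$$
Let $\ell^*_{v,i}$ be the contribution of $\theta>\theta_{v^+}$, with $\theta_{v^+}:=0$ at the root. Let $M^*_{v,i}$ be the integral of $\dim\F_v^\theta$ over the same range.

If $v$ is young, then $\ell_v\le V(\B^{v,i},w)$ by \eqref{gibbs} and Lemma \ref{unshare}, and $\ell_u^*=0$ for $u<v$. If $v$ is old, then \eqref{gibbs} gives
$$\ell_v+\ell^*_{v'}+\ell^*_{v''}\le\ell_{v'}+\ell_{v''}+w_v\log3 .$$
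Sum these inequalities. Using independent columns on the maximal young subtrees in \eqref{V}, we obtain the first of the relations
\begin{equation}\label{tele}
\sum_v\ell^*_{v,i}\le V(\B_{i-1},w)+(\log3)\sum_{v\text{ old at }i}w_v,\qquad\sum_vM^*_{v,i}=\sum_{t_v\ge i}w_v .
\end{equation}
The second holds because masses add, and $M_{v,i}^*$ is the mass removed by truncation at $v^+$.

\medskip\noindent\emph{Step 3: applying the tests.}
Fix $v$, and put $t:=t_v$ and $i_0:=\lceil5t^{0.99}\rceil$. By \eqref{decay}, at most $t^{0.01}$ nodes $u\le v$ have $t_u\ge i_0$. Choose one row below $v$ for each restriction to the coordinates $\ge i_0$. For $i\ge i_0$, the filtration $\F_{v,i}$ and the law $\nu_{v,i}$ depend only on the data listed after Lemma \ref{test}. Since no test fails,
$$\sum_{i\ge i_0}(\ell_{v,i}^*-M^*_{v,i})\ge-2\theta_vt^{0.95}.$$
For the other indices we use $\ell^*_{v,i}\ge0$, and \eqref{decay} with $2^j\asymp t^{0.007}$:
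$$\sum_{i<i_0}M^*_{v,i}\le2\theta_v\sum_{u\le v}\min(t_u,i_0)\ll\theta_v\big\{2^ji_0+(\tfrac45)^jt\big\}\ll w_vt^{0.999}.$$
Summing \eqref{tele} over $i$ now gives, for the original regular weights too,
$$\int_0^\infty V(\B_s,w)\dd s\ge\sum_vw_v\big\{t_v-O(t_v^{1-c})\big\}.$$
The range $s\le b$ contributes $O(\sum w_v)$. So the hypothesis of Lemma \ref{retime} holds if $m_0$ is large, and the tree has at most $k(4n)\ll n^\zeta$ leaves. \qed

\section{The Poisson model: lower bound}

\begin{proposition}\label{low}
For each $\alpha>0$ there is $c_\alpha>0$ such that $\PP(D(n)\ge c_\alpha n^\zeta)\ge1-\alpha$ for all $n\ge1$.
\end{proposition}

By \eqref{exist}, Theorem \ref{T3} and rescaling, it suffices to prove the following. \emph{If a scheme has $K$ leaves, times at most $n$, and large $b$, then $D(n)\ge K/2$ with probability $1-O(b^{-c})$.} In this section $o(1)$ refers to $b\to\infty$.

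By Lemma \ref{law}(ii) and \eqref{scheme}, we have $t_v\le(t_v-t_v^-)\log3+0.896t_v^-$. Hence $t_v^-\le t_v/2$. In particular, at most $2t_p/x$ nodes $u\le p$ have $t_u\ge x$.

\subsection{A lemma}

A \emph{signed sum} is a sum $\sum\eta_iX_i$ with $\eta_i\in\{0,\pm1\}$ not all zero.

\begin{lemma}\label{hit}
Let $a\ge0$ and $\ell$ be integers, with $\ell$ large. Let $A\subset[-\e^{a+\ell},\e^{a+\ell}]$ have measure at least $\e^{a-\ell}$. With probability $\gg1$, the set $A$ contains a signed sum of points with times in $(a+\ell,a+100\ell]$.
\end{lemma}

\begin{proof}
Shift time by $a+\ell$, so that $A\subset[-1,1]$ and $|A|\ge\e^{-2\ell}$. Put $n:=90\ell$ and $N:=N(0,n]$. For a large constant $B$, with probability at least $\frac12$ we have $\sum_{i\le N}\e^{\lceil s_i\rceil}\le B\e^n$ and $N(j,n]\ge0.95(n-j)-B$ for $0\le j\le n$. Condition on such times.

Let $F$ be the average of the $3^N$ translates of $\one_A/|A|$ by the sums $\sum_{i\le N}\eta_iX_i$. Sort pairs of sign vectors by the last cell in which they differ. Since $0.95\log3>1.04$, we get
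$$\E\int F^2\le\frac{3^{-N}}{|A|}+\sum_{1\le j\le n}3^{-N(j,n]}\e^{1-j}\ll\e^{-n}.$$
So, with probability $\gg1$, the set $\{F>0\}\subset[-2B\e^n,2B\e^n]$ has measure $\gg\e^n$. For a large constant $h$, the cell $(n+h-1,n+h]$ contains exactly two points with probability $\gg1$. Their difference has density $\gg\e^{-n}$ on the above interval, and so it falls in $\{F>0\}$ with probability $\gg1$.
\end{proof}

\subsection{The construction}

We attach a column to each point, and thus a set of points to each leaf. Each node imposes an equation, which will be solved with the help of a short interval of time set aside for it.

\medskip\noindent\emph{Groups and clans.}
Give the leaves time $0$. At time $s>b$, a \emph{group} is a maximal subtree whose root has time at most $s(\log s)^3$. A \emph{clan} is a maximal subtree whose root has time at most $s^{1.01}$. Each group lies in a clan.

Choose intervals $I_v=(a_v,a_v+\lceil t_v^{0.7}\rceil]\subset(t_v-t_v^{0.9},t_v)$, with $a_v$ an integer, having the following property. If $u\ne v$ lie in a subtree whose root has time at most $\min(t_u,t_v)^{1.02}$, then
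\begin{equation}\label{sep}
{\rm dist}(I_u,I_v)\ge\min(t_u,t_v)^{0.8}.
\end{equation}
This can be done greedily by increasing time. At each step only $O(t_v^{0.02})$ earlier nodes matter, and each excludes $O(t_v^{0.8})$ positions.

A time $s$ is \emph{reserved} for a clan if $s\in I_u$ for some node $u$ of the clan. This $u$ is unique, by \eqref{sep}. Let $O_v$ be the set of $s\in(b,t_v)$ at which $v$ lies in a group and $s$ is not reserved for its clan. In a range $(x,2x]$, the reserved times concerned lie in $O(x^{0.01})$ intervals $I_u$. With \eqref{sep}, this gives
\begin{equation}\label{O}
\big|(b,t_v)\smallsetminus O_v\big|\ll\frac{t_v}{(\log t_v)^3},\qquad\big|(s,a_v]\cap O_v\big|\ge0.99(a_v-s)\quad(\tfrac23t_v\le s\le a_v).
\end{equation}

\noindent\emph{Columns.}
A point of time $s\le b$ gets the zero column. Let $s>b$. On a clan for which $s\in I_u$ is reserved, the column is given by a sign $\eta$. It is the indicator of the leaves of $u'$ if $\eta=1$, that of the leaves of $u''$ if $\eta=-1$, and zero if $\eta=0$.

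On each group of the other clans we shall draw variables $\delta_v$. Their \emph{ideal law} is the marginal of the Gibbs law of $\Omega(\B_s)$, independently for different points and groups. To form the column, we first reset $\delta_v$ to $0$ whenever $s>a_v$. This is possible since the children of such a $v$ are inactive. The column on the group is then determined, if we take it to be zero when all the variables vanish.

Let $d_{i,v}$ be the variable $\delta_v$ drawn at the point $i$ if $s_i\in O_v$ and $s_i\le a_v$, and put $d_{i,v}:=0$ otherwise. The sums attached to the leftmost leaves of $v'$ and $v''$ differ by
\begin{equation}\label{res}
r_v+\sum_{s_i\in I_v}\eta_iX_i,\qquad r_v:=\sum_id_{i,v}X_i+r_v^0 .
\end{equation}
Here $r_v^0$ is determined by the choices made at the strict descendants of $v$, and involves only points of time at most $t_v/2$. We say that $v$ \emph{succeeds} if its signs $\eta_i$ are not all zero and \eqref{res} has modulus at most $1/t_v$.

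\medskip\noindent\emph{Blocks.}
Two nodes are \emph{linked} if, at some time $s>b$, they are both active and lie in the same group. A \emph{block} is a connected component of a layer for this relation. Say that $v$ \emph{depends on} $u$ if $u<v$, or if $u$ is linked to $v$ and $w_u\ge w_v$. The \emph{cone} of $v$ is the closure of $\{v\}$ under dependence. We claim that
\begin{equation}\label{cone}
\text{the cone of $v$ lies in a subtree whose root has time }t_v^{1+o(1)}.
\end{equation}

Explore the cone one node at a time, and follow the lowest common ancestor of the nodes found. It moves only through a link from a node $u$ already found, and its new time is then at most $t_u(\log t_u)^3$. Let $p$ be its final position, and define $r$ by $2^r=(\log t_p)^3$. At the last move, $u$ has depth at most $r$ below $p$, so $w_v\le w_u\le8^rw_p$. Hence $v$ has depth at most $3r$ below $p$, and there are at most $3r$ moves. Thus $t_p\le t_v(\log t_p)^{9r}$, which proves \eqref{cone}.

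In particular, if $t$ is the largest time in a block $\C$, then all its times are $t^{1+o(1)}$, and $m:=|\C|=t^{o(1)}$.

\medskip\noindent\emph{Drawing the variables.}
We treat the blocks by decreasing weight. The \emph{input} of $\C$ consists of the points with times in $\bigcup_{v\in\C}O_v$, the heavier variables already drawn at these points in the groups concerned, and the numbers $r_v^0$. Let $\nu$ be the law of the new variables obtained by drawing them, independently for each point and group, from the ideal law conditioned on the heavier variables.

Call the points with times in $\bigcup_{v\in\C}I_v$ \emph{private}. A choice of the new variables is \emph{solvable} if some signs on the private points make every node of $\C$ succeed. For the given input, take a coupling of $\nu$ with the Poisson law of the private points that maximises the probability of solvability. Only the set of solvable choices matters, so this is a finite problem. Draw the new variables from this coupling, conditionally on the actual private points and with fresh auxiliary randomness. Choose suitable signs if they exist, and zero signs otherwise.

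\medskip
Fix $\C$, and run the construction on its cone $\K$ alone; this does not alter the outcome on $\K$. Call a block of $\K$ \emph{high} if it has a node of time at least $t^{0.999}$. All its nodes then have time at least $t^{0.998}$. For $s\ge t^{0.997}$, the cone lies in one clan, by \eqref{cone}. So, for $u$ in a high block, $I_u$ meets no $O_v$ and no other $I_v$ with $v\in\K$.

It follows that the private points of a high block are independent of all previous steps and of all points outside the intervals $I_u$ of high blocks. Given these, its new variables have exactly the law $\nu$. Now every time in $\bigcup_{v\in\C}O_v$ exceeds $t^{0.999}$, so only high blocks draw variables there. We deduce two facts.

\begin{itemize}
\item[(a)] The private points of $\C$ are independent of its input.
\item[(b)] For a point $i$ of the input, let $\pi_i$ denote the heavier variables concerned, and put $d_i:=(d_{i,v})_{v\in\C}$. Given the times of these points, the pairs $(\pi_i,d_i)$ follow the ideal law, are independent, and are independent of the values of these points.
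\end{itemize}

\subsection{Dispersion of the residuals}

Write $(\pi_s,d_s)$ for the pair in (b) at a point of time $s$, with $d_s=0$ outside $\bigcup_{v\in\C} O_v$. A \emph{flag} is a decreasing family of spaces $E_s\subset\Q^{\{v\in\C:\,a_v\ge s\}}$ $(s>0)$ that is constant on cells.

\begin{lemma}\label{ent}
For every flag,
$$\Phi(E):=\int_0^\infty\big\{H(d_s\bmod E_s\mid\pi_s)+\dim E_s\big\}\dd s\ge\sum_{v\in\C}a_v .$$
\end{lemma}

\begin{proof}
The function $\Phi$ takes finitely many values, and $\Phi(E+E')+\Phi(E\cap E')\le\Phi(E)+\Phi(E')$. Hence there is a largest minimiser. By Lemma \ref{law}(i), $\Phi$ is invariant under changing the sign of any coordinate; the marginals inherit that symmetry because a group contains the descendants of its nodes. The largest minimiser is invariant too, so it consists of coordinate spaces. Thus we may assume that $E_s=\Q^{\{v:\,s_v\ge s\}}$, with $0\le s_v\le a_v$.

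Put $J(s):=\{v\in\C:s_v<s\le a_v,\ s\in O_v\}$. Entropy is subadditive and decreases under conditioning, so the entropy in $\Phi$ is at least $H_s(J(s))$. It remains to show that
$$\int H_s(J(s))\dd s\ge\sum_{v\in\C}(a_v-s_v).$$
If $s_v\ge\frac23t_v$, removing $v$ from all the $J(s)$ lowers the integral by at least $1.03\cdot0.99(a_v-s_v)$, by Lemma \ref{law}(ii) and \eqref{O}. So we may assume that $s_v<\frac23t_v$ for all remaining $v$.

Now include each of these $v$ in $J(s)$ for all $s\in(s_v,t_v)$. By \eqref{O}, the integral increases by $O(\sum t_v/(\log t_v)^3)$. By Lemma \ref{close} with $\kappa=1$ and $e_v=t_v\eps(t_v)$, it is then at least $\sum\{t_v-s_v+t_v\eps(t_v)\}$. This suffices for large $b$.
\end{proof}

Given the input, $r=(r_v)_{v\in\C}$ is a function of $d=(d_i)_i$. Call a choice $d$ \emph{good} if
\begin{equation}\label{good}
|r_v(d)|\le\e^{a_v+t^{0.6}}-1\quad(v\in\C),\qquad\nu\big\{d':|r(d')-r(d)|_\infty\le1\big\}\le\exp\Big(t^{0.6}-\sum_{v\in\C}a_v\Big).
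\end{equation}

\begin{lemma}\label{disp}
With probability $1-O(1/t)$, the input is such that the good choices have $\nu$-measure at least $1-1/t$.
\end{lemma}

\begin{proof}
It suffices to show that $d$ is good with probability $1-O(t^{-2})$. The first condition follows from Markov's inequality, since $|r_v|\le\sum_{s_i\le a_v}X_i$.

To a pair $d,d'$ attach the flag $E_s:={\rm span}\{d_i-d_i':\lceil s_i\rceil\ge s\}$. At most $\{5^m(t+1)\}^m=\exp(t^{o(1)})$ flags arise in this way. For a given flag, put
$$Y(E):=-\sum_i\log\PP\big(d_i'-d_i\in E_{s_i}\mid s_i,\pi_i,d_i\big).$$
By (b), this is a compound Poisson sum of non-negative terms. Its mean is $\int H(d_s\bmod E_s\mid\pi_s)\dd s$. Since $d_s$ takes at most $3^m$ values, its variance is $O(m^2t)$. The exponential Markov inequality, with $\e^{-x}\le1-x+x^2/2$, shows that it falls below its mean by more than $t^{0.55}$ with probability at most $\exp(-ct^{0.1}/m^2)$. We may therefore assume that this happens for none of our flags.

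Now fix the times, the $\pi_i$ and $d$. The choices $d'$ with flag $E$ have $\nu$-measure at most $\e^{-Y(E)}$. For each of them, fix all values except those of points at which $E$ jumps, one for each dimension. A non-zero integer minor has modulus at least $1$. So the probability over the values that $|r(d')-r(d)|_\infty\le1$ is at most $(2\e)^m\exp(-\int\dim E_s\dd s)$.

By Lemma \ref{ent}, the measure in \eqref{good} has expectation at most $\exp(2t^{0.55}-\sum a_v)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Completion of the proof}

Fix an input as in Lemma \ref{disp}, and let $\mathcal A$ be a set of choices with $\nu(\mathcal A)\ge2/t$. By \eqref{good}, it contains at least $t^{-1}\exp(\sum a_v-t^{0.6})$ good choices whose vectors $r$ are more than $1$ apart. The disjoint boxes $\prod_v[-r_v-1/t_v,-r_v+1/t_v]$ attached to them form a set of density at least $2^m\exp(-t^{0.61})$ in $\prod_v[-\e^{a_v+t^{0.6}},\e^{a_v+t^{0.6}}]$.

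We hit this set one coordinate at a time. If a set has density $\alpha$, the first coordinates whose fibre has density at least $\alpha/2$ form a set of density at least $\alpha/2$. So at each step it suffices to find a signed sum, from the fresh interval $I_v$, in a given subset of $[-\e^{a_v+t^{0.6}},\e^{a_v+t^{0.6}}]$ of measure at least $\exp(a_v-t^{0.61})$. Lemma \ref{hit}, with $\ell=100^j\lceil t^{0.61}\rceil$, provides $\gg\log t$ independent trials inside $I_v$. Hence $\mathcal A$ contains a solvable choice with probability $1-O(mt^{-c})$.

By the weighted form of Hall's marriage theorem, the optimal coupling fails with probability
$$\max_{\mathcal A}\big\{\nu(\mathcal A)-\PP(\mathcal A\text{ contains a solvable choice})\big\}\ll t^{-c}.$$
In view of (a) and Lemma \ref{disp}, each node $v$ succeeds with probability $1-O(t_v^{-c})$.

Call a leaf \emph{safe} if all its ancestors succeed. Times at least double along a branch, so a given leaf is safe with probability $1-O(b^{-c})$. By Markov's inequality, at least $K/2$ leaves are safe with probability $1-O(b^{-c})$. The sum attached to a safe leaf differs from that of the leftmost leaf by at most $\sum1/t_v\le2/b$, the sum being over its ancestors. Two safe leaves have different sets, because some sign at their lowest common ancestor is non-zero. Hence $D(n)\ge K/2$. \qed

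\section{Average order: proof of Theorem \ref{T1}}\label{S5}

Implied constants may now depend on $g$.

\subsection{Reductions}

Let $T(z)$ be the sum of $g(n)\Delta(n)/n$ over squarefree $n$ with no prime factor exceeding $z$. It is shown in \cite[\S2.1]{BT1} that $S(x;g)\ll xT(x)/\log x$.

For a converse, we use $\Delta(m)\le\Delta(mp)\le2\Delta(m)$. Inserting the factor $\log n=\sum_{p\mid n}\log p$ multiplies $T(z)$ by $O(\log z)$. So, if $z=x^{1/u}$ with $u$ a large constant, the integers $m\le x^{1/3}$ contribute at least half of $T(z)$. Counting the products $mp$ with $\sqrt x<p\le x/m$, we obtain $S(x;g)\gg xT(x^{1/u})/\log x$.

Form a multiset in which each prime $p\le z$ occurs, independently, a Poisson number of times with mean $g(p)/p$. Let $D_g(z)$ be the largest number of subsets whose sums of logarithms lie in a unit interval. Each copy of a repeated prime at most doubles $D_g(z)$, and the product $\prod_p\{1+\sum_{\nu\ge2}(2g(p)/p)^\nu/\nu!\}$ converges. Hence
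$$T(z)\asymp(\log z)^y\,\E D_g(z).$$

For $t>0$, let $p(t)$ be the least prime with $\sum_{p\le p(t)}g(p)/p\ge yt$. By \eqref{pnt}, we have $\log p(t)=B\e^t+O(\e^{-t})$ for some $B>0$. Define $L=\log_2z+O(1)$ by $yL=\sum_{p\le z}g(p)/p$. The primes $p(\log X_i)$ with $\log X_i\le L$ have the law of our multiset. If $D$ is the analogue of $D(n)$ for these points, then
\begin{equation}\label{couple}
D/(1+Y)\ll D_g(z)\ll(1+Y)D,\qquad Y:=\sum_i1/X_i .
\end{equation}
Adding a point at most doubles $D$, so Mecke's formula gives $\E(YD)\le2y\,\E D$. By the Cauchy--Schwarz inequality, also $\E\{D/(1+Y)\}\gg\E D$. Thus $\E D_g(z)\asymp\E D$. By monotonicity in $L$, it remains to prove that
\begin{equation}\label{goal}
\E D(n)\asymp n^{1+\zeta}\quad(y=1),\qquad\E D(n)\asymp\e^{(y-1)n}\quad(y>1).
\end{equation}

\subsection{Two lemmas}

Put $W_j:=2^{N(0,j]}\e^{-j}$ and $W_n^*:=\max_{0\le j\le n}W_j$. Let $\sigma(a,n)$ be the counting measure of the subset sums of the points with times in $(a,n]$. Let $\varphi$ be the Fej\'er kernel, with $\widehat\varphi(\theta)=(1-|\theta|)^+$. Then $D(n)\ll\|\varphi*\sigma(0,n)\|_\infty$.

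\begin{lemma}\label{crude}
Let $G$ be integrable, with spectrum in $[-B,B]$, where $B\ge1$. Condition on the times and put $N:=N(0,n]$. Then
$$\big(\E\|G*\sigma(0,n)\|_\infty^2\big)^{1/2}\ll(N+1)\,\e^{O(\sqrt{n+\log B})}\big(\|G\|_\infty+W_n^*\|G\|_1\big).$$
\end{lemma}

\begin{proof}
Put $F_0:=|G|$, $F_i:=F_{i-1}+F_{i-1}(\cdot-X_i)$ and $M:=\|G\|_\infty+2W^*_n\|G\|_1$. For $i<N$, the density of $X_{i+1}$ is at most $M/\int F_i$. Expand $F_{i+1}^q$ and use $\int F^r\int F^{q-r}\le\int F\int F^{q-1}$. The quantities $M_{q,i}:=\E\int F_i^q/\int F_i$ then satisfy
$$M_{q,i+1}\le M_{q,i}+2^qM\,M_{q-1,i},\qquad M_{q,0}\le M^{q-1},\qquad M_{1,i}=1 .$$
By induction on $q$, we get $M_{q,N}\le\{2^q(N+1)M\}^{q-1}$. Also $\int F_N\le\e^nM$. By Bernstein's inequality, $\|G*\sigma(0,n)\|_\infty\ll B^{1/q}\|F_N\|_q$. Take $q:=2+\lfloor\sqrt{n+\log B}\rfloor$.
\end{proof}

Let $R_j$ be the event $W_j=W_j^*$. Let $\E^*$ and $\PP^*$ refer to intensity $2y$.

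\begin{lemma}\label{rec}
We have $\E^*\{\one_{R_j}(D(j)/W_j)^2\}\ll1$.
\end{lemma}

\begin{proof}
Put $\varphi_h(x):=\e^{-h}\varphi(\e^{-h}x)$ and $G_i:=(\varphi-\varphi_1)*\sigma(0,i)$. We have
$$D(j)\ll W_j+\sum_{0\le h<j}2^{N(0,h]}\,\|(\varphi_h-\varphi_{h+1})*\sigma(h,j)\|_\infty .$$
After shifting time by $h$, the term of index $h$ divided by $W_j$ becomes $\|G_i\|_\infty/W_i$ with $i=j-h$, and $R_j$ implies $R_i$. So it suffices to show that
$$\E^*\{\one_{R_i}(\|G_i\|_\infty/W_i)^2\}\ll\e^{-ci}.$$

Fix a small $\eta>0$. With probability $1-O(\e^{-ci})$ we have $|N(0,a]-2ya|\le\eta i$ for all $a\le i$. The complementary event contributes acceptably, by Lemma \ref{crude}. Condition on times satisfying these inequalities. Write $\lesssim$ for bounds in mean square that hold up to a factor $\e^{O(\eta i+\sqrt i)}$.

Put $h:=\lfloor i/2\rfloor$, $N:=N(0,h]$ and $\lambda:=2y\log2-1>0.3$. Lemma \ref{crude} gives $\|G_h\|_\infty\lesssim\e^{\lambda h}$. Next, a point of time $s$ satisfies $\E|1+\e^{{\rm i}\theta X}|^2=2+O(\e^{-s}/|\theta|)$. For $|\theta|=\e^{-\beta}\le1$, the Fourier transform of $\sigma(0,h)$ is therefore $\lesssim2^N\e^{-0.65(h-\beta)}$. Since $\widehat\varphi(\theta)-\widehat\varphi_1(\theta)\ll|\theta|$, Plancherel's formula gives $\|G_h\|_2\lesssim2^N\e^{-0.65h}$.

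Use the Cauchy--Schwarz inequality for $|x|\le2(N+1)\e^{1.1h}$, and the decay of $\varphi$ elsewhere. We get $\|G_h\|_1\lesssim2^N\e^{-0.1h}$, that is, $\e^{-h}\|G_h\|_1\lesssim\e^{(\lambda-0.1)h}$.

Finally apply Lemma \ref{crude} to $G_h(\e^hx)$, with $B=\e^h$ and the points of $(h,i]$ shifted by $h$. This yields
$$\|G_i\|_\infty\lesssim\e^{\lambda h}+\e^{\lambda h}\e^{(\lambda-0.1)h}\lesssim W_i\,\e^{-0.1h},$$
which suffices if $\eta$ is small.
\end{proof}

\subsection{Completion of the proof}

Put $Z_j:=2+\e^{-j}\sum_{s_i\le j}X_i$. Covering and the pigeonhole principle give
$$W_jD(j,n)/Z_j\le D(n)\le D(j)Z_jD(j,n)\qquad(0\le j\le n).$$
Use this at the index $j$ where $W_j=W_n^*$, which is unique because $\log2$ is irrational. The event that this index is $j$ is the intersection of $R_j$ with the independent event that the shifted process satisfies $W^*_{n-j}\le1$.

For a function $F$ of the points in $(0,j]$, we have $\E(W_jF)=\e^{(y-1)j}\E^*F$. Moreover $\E^*Z_j^2\ll1$. Also $\PP^*(R_j)\gg1$, because $\log W_j$ is a random walk with positive drift under $\PP^*$. With Lemma \ref{rec}, these facts give
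$$\E^*(\one_{R_j}/Z_j)\gg1,\qquad\E^*\{\one_{R_j}Z_jD(j)/W_j\}\ll1 .$$
Consequently
\begin{equation}\label{conv}
\E D(n)\asymp\sum_{0\le j\le n}\e^{(y-1)j}\beta_{n-j},\qquad\beta_n:=\E\{D(n)\one_{W_n^*\le1}\}.
\end{equation}

When $W_n^*\le1$ we have $N(0,n]\le2n$, so Lemma \ref{crude} gives
\begin{equation}\label{L2}
\E\{D(n)^2\one_{W^*_n\le1}\}\ll\e^{O(\sqrt n)}.
\end{equation}
Since $\beta_0=1$, this proves \eqref{goal} for $y>1$.

Let $y=1$. The walk $\log W_j$ now has negative drift, so $\PP(W^*_n\le1)\gg1$. Proposition \ref{low}, with $\alpha$ small, gives $\beta_n\gg n^\zeta$. For the upper bound, split according to the least $m$ for which $G_m$ holds. Proposition \ref{up}, the Cauchy--Schwarz inequality and \eqref{L2} give
$$\beta_n\ll n^\zeta\sum_{m\ge m_0}\exp\big\{O(\sqrt m)-\tfrac12m^{2/3}\big\}\ll n^\zeta\qquad(n\ge1).$$
Inserting $\beta_n\asymp(n+1)^\zeta$ in \eqref{conv} proves \eqref{goal}. \qed

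\section{Normal order: proof of Theorem \ref{T2}}

By Propositions \ref{up} and \ref{low}, the variables $\log(D(n)/n^\zeta)$ form a tight family. By \eqref{couple} with $g=\one$, so do the variables $\log\{D_{\one}(z)/(\log_2z)^\zeta\}$.

Let $\nu_p$ be independent, with $\PP(\nu_p\ge j)=p^{-j}$. Couple $\nu_p$ with the Poisson multiplicity of $p$ so that they are equal and at most $1$ outside an event on which their sum has integral $O(1/p^2)$. Adding a prime factor multiplies $\Delta$, or $D_\one$, by a number in $[1,2]$. Hence the logarithm of the ratio of $\Delta(\prod_{p\le z}p^{\nu_p})$ to $D_\one(z)$ has bounded absolute mean.

Now let $n$ be uniform on $[1,x]$, put $z:=x^{1/u}$, and let $n_z$ be the largest divisor of $n$ composed of primes $\le z$. By the Kubilius model theorem \cite{Te2}, the total variation distance between the laws of $n_z$ and $\prod_{p\le z}p^{\nu_p}$ is $\ll u^{-u}+x^{-1/2}$. Moreover
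$$\Delta(n_z)\le\Delta(n)\le2^u\Delta(n_z).$$
Taking $u$ large and fixed, we see that for each $\alpha>0$ there is $C_\alpha$ such that
$$C_\alpha^{-1}\le\Delta(n)/(\log_2x)^\zeta\le C_\alpha$$
for all but $\alpha x$ integers $n\le x$, when $x$ is large. Since $\log_2n\sim\log_2x$ for $\sqrt x<n\le x$, the theorem follows. \qed

\end{document}
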